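\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gX}{\mathfrak{X}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
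\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}

\title[Determination by twisted central values]{Twisted central $L$-values for $\GL_{2n}$:\\ determination and algebraic independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67; Secondary: 11F70, 11F75, 11F80}

\begin{document}

\begin{abstract}
Let $\Pi$ be a unitary cohomological cuspidal representation of $\GL_{2n}$ over a totally real field, with a Shalika model. We prove that the absolute values of the central values $L(\half,\Pi\otimes\chi)$, for $\chi$ of finite order, determine $\Pi$ among all such representations, unless they all vanish. For this class this settles, in every even rank, the determination problem of Luo and Ramakrishnan, on which earlier results concern $\GL_2$ and $\GL_3$. More generally, the twisted central values of finitely many distinct such representations are algebraically independent functions of $\chi$, as soon as their product is not identically zero. The proof recovers Euler factors as $p$-adic limits from central values. It needs neither a moment estimate nor an ordinary prime.
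\end{abstract}

\maketitle

\section*{Introduction}

Luo and Ramakrishnan \cite{LR} discovered that a holomorphic newform can be recognized from the central values of its twists by Dirichlet characters. This raises the problem of whether the numbers $L(\half,\Pi\otimes\chi)$, with $\chi$ running over the Hecke characters of finite order, determine a cuspidal automorphic representation $\Pi$ of $\GL_N$. Li \cite{Li} treated $\GL_2$ over number fields. For $\GL_3$ there are theorems of Chinta--Diaconu \cite{CD} and Munshi--Sengupta \cite{MS} over $\Q$, and of Kuan--Lesesvre \cite{KL} over number fields. These works read the Hecke eigenvalues off the main term of a first moment. For $N\geqslant4$ the problem has, to our knowledge, remained open; see \cite[\S1.1]{KL}. Radziwi{\l}{\l} and Yang \cite{RY} evaluated a first moment for $\GL_4/\Q$ in order to prove non-vanishing, and this is at the limit of the analytic methods. For instance, it was not known whether the values $L(\half,\Sym^5 f\otimes\chi)$ single out Ramanujan's $\Delta$ among the eigenforms $f$ of level one.

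Let $F$ be a totally real field. By a \emph{character} we mean a Hecke character of $F$ of finite order, and $\mathfrak f_\chi$ denotes the finite part of its conductor. Let $\cA_n$ be the set of unitary cuspidal automorphic representations of $\GL_{2n}/F$ which are cohomological and have a Shalika model, and let $\cA=\bigcup_{n\geqslant 1}\cA_n$. These are the regular algebraic cuspidal representations of symplectic type whose central point is critical, normalized so that this point is $s=\half$. All $L$-functions are taken without their archimedean factors.

\begin{theoremletter}\label{thm:A}
Let $\Pi\in\cA_n$ and $\Pi'\in\cA_{n'}$. Assume that
\begin{equation}\label{eq:NV}
L(\half,\Pi\otimes\chi)\neq0\quad\text{for at least one character }\chi.
\end{equation}
Suppose that there is a real-valued function $c$ on the ideals of $\cO_F$ such that
\[
|L(\half,\Pi\otimes\chi)|=c(\mathfrak f_\chi)\,|L(\half,\Pi'\otimes\chi)|
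\]
for all but finitely many characters $\chi$. Then $n=n'$ and $\Pi\cong\Pi'$.
\end{theoremletter}

Condition \eqref{eq:NV} is necessary: if it fails, then $\Pi$ cannot be told apart from its own twists. It is expected always to hold, and we do not prove this. It is known for $n=1$, for $\GL_4/\Q$, and in every rank for representations with an ordinary prime and more than one critical point (see Corollary \ref{cor:uncond}). The last case includes all odd symmetric powers of $\Delta$.

Theorem \ref{thm:A} follows from a description of all polynomial relations between twisted central values, for which no non-vanishing hypothesis is needed. For $I\subseteq\{1,\dots,r\}$, let $\C^I\subseteq\C^r$ be the subspace on which the coordinates outside $I$ vanish.

\begin{theoremletter}\label{thm:B}
Let $\Pi_1,\dots,\Pi_r\in\cA$ be pairwise non-isomorphic. For a character $\xi$ put $I(\xi)=\{i\mid L(\half,\Pi_i\otimes\xi)\neq0\}$. For every $B\geqslant0$, the Zariski closure of the set of points
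\[
\big(L(\half,\Pi_1\otimes\chi),\dots,L(\half,\Pi_r\otimes\chi)\big)\in\C^r,\qquad \chi\text{ of order}>B,
\]
is $\bigcup_\xi\C^{I(\xi)}$, where $\xi$ runs over all characters. In particular, the $r$ functions $\chi\mapsto L(\half,\Pi_i\otimes\chi)$ are algebraically independent over $\C$ if and only if their product is not identically zero. The same assertions hold for the functions $\chi\mapsto|L(\half,\Pi_i\otimes\chi)|^2$.
\end{theoremletter}

A sharper form, using only characters of $p$-power order for one prime $p$, is Theorem \ref{thm:main}. Theorem \ref{thm:B} appears to be new even for elliptic curves over $\Q$, where it shows that the functions $\chi\mapsto L(E,\chi,1)$, one for each isogeny class, are algebraically independent (Corollary \ref{cor:examples}). It also yields twisted central values that generate Hecke fields (Corollary \ref{cor:hecke}).

\medskip

The argument has an automorphic half and a Galois half. For a finite place $v$, let $C_v$ be the ray class group modulo $v$. The central values of the twists of $\Pi$ by the characters of $C_v$, with the Euler factor at $v$ removed, are the Fourier coefficients of an element $\theta_v(\Pi)\in\C[C_v]$. We express $\theta_v(\Pi)$ through the periods of one fixed cohomology class along the components of a finite covering of the cycle attached to $\GL_n\times\GL_n$. Its coefficients are therefore $p$-adically bounded, uniformly in $v$ (Theorem \ref{thm:theta}). Consequently, a polynomial relation that holds at the ramified characters of $C_v$ also holds at the trivial character, up to an error which is small when $\#C_v$ is highly divisible by $p$. At the trivial character the Euler factor at $v$ becomes visible. Letting $v$ vary and applying Chebotarev's theorem, we find that the Zariski closure in Theorem \ref{thm:B} is stable under multiplication by characteristic polynomials of many Galois elements. Some $p$-adic Hodge theory shows that these multipliers generate a Zariski dense subgroup of $(\C^\times)^r$.

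Several ingredients come from earlier work. The cohomological interpretation of the Friedberg--Jacquet integral \cite{FJ} is due to Ash--Ginzburg \cite{AG} and Grobner--Raghuram \cite{GR}, and its archimedean non-vanishing to Sun \cite{Sun}. We use it with integral coefficients, as do Dimitrov--Januszewski--Raghuram \cite{DJR}, who obtain congruences for twists of $p$-power conductor. For $\GL_2/\Q$, the elements $\theta_v(\Pi)$ are variants of those of Mazur and Tate \cite{MT}. The resulting congruences between ramified twists and Euler factors were used to propagate non-vanishing by Fearnley--Kisilevsky--Kuwata \cite{FKK}, Kriz--Nordentoft \cite{KN} and Fischer--Nordentoft \cite{FN}. The last paper also treats higher rank under rationality assumptions, and our Lemma \ref{lem:orderly} is an analogue in characteristic zero of the existence of its ``orderly primes''. Our auxiliary places $v$ are chosen as in the theory of Euler systems \cite{Ru}. For modular curves one can also recover a modular symbol from its special values by using generators of homology (see \cite[\S3]{KM}); no such generators are needed here.

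The method relies on characters of unbounded order, and it says nothing about determination by quadratic twists alone.

\tableofcontents

\section{\bf Cohomological periods}\label{sec:periods}

Let $\A$ be the ring of adeles of $F$. Let $G=\GL_{2n}$, with center $Z$, and let $H=\GL_n\times\GL_n$, embedded block diagonally. For $h=(h_1,h_2)\in H$ put $\nu(h)=\det h_1/\det h_2$. The subscript $\infty$ denotes points over $F\otimes\mathbb R$, and the superscript $\circ$ an identity component. Put
\[
K_\infty=Z_\infty^\circ\prod_{\sigma\mid\infty}\SO_{2n}(\mathbb R),\qquad
U_\infty=Z_\infty^\circ\prod_{\sigma\mid\infty}\big(\SO_n(\mathbb R)\times\SO_n(\mathbb R)\big).
\]
Write $\mathfrak g,\mathfrak h,\mathfrak k,\mathfrak u$ for the Lie algebras of $G_\infty,H_\infty,K_\infty,U_\infty$. The manifold $D=H_\infty^\circ/U_\infty$ has dimension $t=[F:\Q](n^2+n-1)$. We fix a basis $\mathbf e$ of $\wedge^t(\mathfrak h/\mathfrak u)$, which gives $D$ an invariant orientation and volume form.

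\subsection{Shalika models and zeta integrals}\label{sec:zeta}
Fix a non-trivial additive character $\psi$ of $F\backslash\A$ and a representation $\Pi\in\cA_n$. By definition there is a Hecke character $\eta$, with $\eta^n$ equal to the central character $\omega_\Pi$, such that the Shalika period maps $\Pi$ isomorphically onto a space $\cS(\Pi)=\otimes'_w\cS(\Pi_w)$ of functions $W$ on $G(\A)$ satisfying
\begin{equation}\label{eq:shalika}
W\left(\begin{pmatrix}h&\\&h\end{pmatrix}\begin{pmatrix}1&X\\&1\end{pmatrix}g\right)=\eta(\det h)\,\psi(\tr X)\,W(g).
\end{equation}
Moreover $\Pi\cong\Pi^\vee\otimes\eta$. As $\Pi$ is unitary and cohomological, $\omega_\Pi$ has finite order, and hence so does $\eta$. The set $\cA_n$ is stable under twisting by characters, and therefore under taking contragredients. See \cite[\S4.1]{DJR} and \cite[\S2]{JST} for these facts.

For $\varphi\in\Pi$, $W_w\in\cS(\Pi_w)$ and a character $\chi$, put
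\begin{align*}
\Psi(s,\varphi,\chi)&=\int_{Z(\A)H(F)\backslash H(\A)}\varphi(h)\,\chi(\nu(h))\,|\nu(h)|^{s-\frac12}\,\eta^{-1}(\det h_2)\,dh,\\
\zeta_w(s,W_w,\chi_w)&=\int_{\GL_n(F_w)}W_w(\diag(h,1_n))\,\chi_w(\det h)\,|\det h|^{s-\frac12}\,dh,
\end{align*}
where $\GL_n(\cO_w)$ has volume one. We use two results of Friedberg and Jacquet \cite[Props.~2.3, 3.1, 3.2]{FJ}; see also \cite[\S2.4]{JST}.
\begin{enumerate}
\item[(Z1)] The integral $\Psi(s,\varphi,\chi)$ converges absolutely for all $s$ and is entire. For a suitable Haar measure, if $\varphi$ corresponds to $\otimes_wW_w$, then $\Psi(s,\varphi,\chi)=\prod_w\zeta_w(s,W_w,\chi_w)$ for $\Re(s)\gg0$.
\item[(Z2)] For each finite place $w$ there is $W_w\in\cS(\Pi_w)$ with $\zeta_w(s,W_w,\chi_w)=L(s,\Pi_w\otimes\chi_w)$ for all unramified $\chi_w$. For almost all $w$ one can take the spherical vector with $W_w(1)=1$.
\end{enumerate}
We fix vectors as in (Z2) and put $W_f=\otimes_{w\nmid\infty}W_w$.

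\subsection{The archimedean vector}\label{sec:arch}
Let $V$ be the irreducible algebraic representation of $\mathrm{Res}_{F/\Q}G$ with respect to which $\Pi$ is cohomological. It is defined over the Galois closure $F'\subset\C$ of $F$. Since $\Pi$ is unitary, the highest weight $\mu$ of $V$ satisfies $\mu_{\sigma,i}+\mu_{\sigma,2n+1-i}=0$. Hence $Z$ acts trivially on $V$, the point $s=\half$ is critical, and there is a non-zero $H$-invariant linear form $\kappa:V\to F'$ \cite[\S\S6.1--6.3]{GR}.

Sun's theorem (\cite{Sun}, \cite[Thm.~6.6.2]{GR}) provides a cocycle
\[
\Xi\in\Hom_{K_\infty}\big(\wedge^t(\mathfrak g/\mathfrak k),\ \cS(\Pi_\infty)\otimes V_\C\big)
\]
with the following property. For $W_\infty=(1\otimes\kappa)(\Xi(\mathbf e))$, the meromorphic function $\zeta_\infty(s,W_\infty,1)$ is holomorphic at $s=\half$, and
\begin{equation}\label{eq:sun}
z_\infty:=\zeta_\infty(\half,W_\infty,1)\neq0 .
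\end{equation}
From now on $\varphi\in\Pi$ is the cusp form corresponding to $W_\infty\otimes W_f$. It is right $U_\infty$-invariant, because $\mathbf e$ and $\kappa$ are $U_\infty$-invariant.

\subsection{Periods along automorphic cycles}
Fix a principal congruence subgroup $K\subset G(\A_f)$, of modulus $\mathfrak m$, which is so small that
\begin{enumerate}
\item[(K1)] $K$ fixes $W_f$, and $\eta$ is trivial on the units of $\widehat{\cO}_F$ congruent to $1$ modulo $\mathfrak m$;
\item[(K2)] $G(F)\cap gKK_\infty g^{-1}\subset Z(F)$ for all $g\in G(\A)$.
\end{enumerate}
For $g\in G(\A_f)$ put $\Gamma_g=H(F)\cap H_\infty^\circ\, gKg^{-1}$. By (K2), the quotient $S_K=G(F)\backslash G(\A)/KK_\infty$ is a manifold, and $\Gamma\backslash D$ is a connected oriented manifold for every subgroup $\Gamma\subseteq\Gamma_g$.

Fix a prime $p$. Let $R$ be the integral closure of $\Z_{(p)}$ in $\C$, and let $\A_f^p$ denote the finite adeles away from $p$.

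\begin{prop}\label{prop:periods}
There is a finitely generated $R$-submodule $\cL_0\subset\C$ which contains
\begin{equation}\label{eq:period}
\int_{\Gamma\backslash D}\varphi(hg)\,dh
\end{equation}
for every $g\in G(\A_f^p)$ and every subgroup $\Gamma\subseteq\Gamma_g$ of finite index.
\end{prop}

\begin{proof}
Let $\cV$ be the local system on $S_K$ defined by the $G(F)$-module $V_\C$. Tensoring $\Xi$ with $W_f$ gives a cocycle $\Xi'$ with values in $\Pi^K\otimes V_\C$. It defines a closed, rapidly decreasing, $\cV$-valued $t$-form $\omega$ on $S_K$, whose value at $x\in G(\A)$ on a left-invariant multivector $\mathbf y$ is $x_\infty\cdot\Xi'(\mathbf y)(x)$. By \cite{Bo}, $\omega$ has a class $[\omega]\in \mathrm H^t_c(S_K,\cV)$.

The map $i:\Gamma\backslash D\to S_K$, $h\mapsto hg$, is proper \cite[Lem.~2.7]{Ash}. Since $\kappa$ is $H$-invariant, it defines a morphism from $i^*\cV$ to the constant sheaf, and $\kappa(i^*\omega)=\varphi(hg)\,dh$. Thus \eqref{eq:period} is the image of $[\omega]$ under
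\begin{equation}\label{eq:ev}
\mathrm H^t_c(S_K,\cV)\xrightarrow{\ \kappa\circ i^*\ }\mathrm H^t_c(\Gamma\backslash D,\C)\xrightarrow{\ \sim\ }\C,
\end{equation}
where the last map is the pairing with the fundamental class (see \cite[\S6]{GR}, \cite[\S4.3]{DJR}).

Let $R'=R\cap F'$. Choose an $R'$-lattice $\Lambda\subset V$ which is stable under $G(\cO_F\otimes\Z_{(p)})$, scaled so that $\kappa(\Lambda)\subseteq R'$. Write $K=K_pK^p$. By weak approximation,
\[
S_K=\Gamma^p\backslash\big(G_\infty^\circ/K_\infty\times G(\A_f^p)/K^p\big),\qquad \Gamma^p=G(F)\cap G_\infty^\circ K_p\,G(\A_f^p).
\]
The group $\Gamma^p$ preserves $\Lambda$. So $\Lambda$ defines a local system $\cV_\Lambda\subset\cV$, and $\mathrm H^t_c(S_K,\cV)=\mathrm H^t_c(S_K,\cV_\Lambda)\otimes_{R'}\C$. Write $[\omega]$ as a finite sum $\sum_j\Omega_j\phi_j$, with $\Omega_j\in\C$ and $\phi_j\in\mathrm H^t_c(S_K,\cV_\Lambda)$.

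As $g\in G(\A_f^p)$, the pull-back $i^*\cV_\Lambda$ is the local system attached to the $\Gamma$-module $\Lambda$. Hence \eqref{eq:ev} sends each $\phi_j$ into $R'$, and we may take $\cL_0=\sum_jR\,\Omega_j$.
\end{proof}

\section{\bf Group ring elements attached to representations of $\GL_{2n}$}\label{sec:theta}

We keep the notation of \S\ref{sec:periods}. Let $v\nmid p\mathfrak m$ be a finite place such that $\psi_v$ has conductor $\cO_v$ and $W_v$ is spherical with $W_v(1)=1$. This excludes only finitely many places. Let $\varpi$ be a uniformizer at $v$, let $\F_v$ be the residue field, and put $q=q_v=\#\F_v$. The formula $\psi_0(x)=\psi_v(\varpi^{-1}x)$ defines a non-trivial additive character of $\F_v$.

The ray class group
\[
C_v=F^\times\backslash\A^\times/F_\infty^\times(1+\varpi\cO_v)\prod_{w\nmid v\infty}\cO_w^\times
\]
sits in an exact sequence
\begin{equation}\label{eq:ray}
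\cO_F^\times\to\F_v^\times\to C_v\to\mathrm{Cl}_F\to1 .
\end{equation}
We extend characters of $C_v$ linearly to $\C[C_v]$, and write $L^{(v)}$ for an $L$-function without its Euler factor at $v$.

\subsection{A local test vector}
For $X\in M_n(\cO_v)$ put $u(X)=\left(\begin{smallmatrix}1&\varpi^{-1}X\\&1\end{smallmatrix}\right)\in G(F_v)$. The right translates $u(X)W_v$ and $u(X)\varphi$ depend only on the image of $X$ in $M_n(\F_v)$. For a character $\chi$ of $C_v$ put
\[
a_\chi(X)=q^{-n^2}\sum_{Y\in\GL_n(\F_v)}\chi_v(\det Y)^{-1}\,\psi_0(-\tr YX).
\]

\begin{lemma}\label{lem:local}
The vector $W_\chi=\sum_{X\in M_n(\F_v)}a_\chi(X)\,u(X)W_v$ satisfies $\zeta_v(s,W_\chi,\chi_v)=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:shalika}, for $h\in\GL_n(F_v)$ and $X\in M_n(\cO_v)$ we have
\[
(u(X)W_v)(\diag(h,1_n))=\psi_v(\varpi^{-1}\tr hX)\,W_v(\diag(h,1_n)).
\]
Taking $X\in\varpi M_n(\cO_v)$ shows that $W_v(\diag(h,1_n))=0$ unless $h\in M_n(\cO_v)$. For $h\in M_n(\cO_v)$, Fourier inversion on $M_n(\F_v)$ shows that $\sum_Xa_\chi(X)\psi_0(\tr hX)$ equals $\chi_v(\det h)^{-1}$ if $h\in\GL_n(\cO_v)$, and $0$ otherwise. The integrand of $\zeta_v(s,W_\chi,\chi_v)$ is therefore the characteristic function of $\GL_n(\cO_v)$.
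\end{proof}

A character of $C_v$ is unramified away from $v$ and trivial at infinity. So (Z1), (Z2), Lemma \ref{lem:local} and analytic continuation give
\begin{equation}\label{eq:birch}
\sum_{X\in M_n(\F_v)}a_\chi(X)\,\Psi(\half,u(X)\varphi,\chi)=z_\infty\, L^{(v)}(\half,\Pi\otimes\chi).
\end{equation}

\subsection{Uniform boundedness}

\begin{theorem}\label{thm:theta}
Let $\Pi\in\cA$ and let $p$ be a prime. There is a finitely generated $R$-submodule $\cL\subset\C$ with the following property. For all but finitely many finite places $v$, there is an element $\theta_v(\Pi)\in\C[C_v]$, with coefficients in $\cL$, such that
\[
\chi(\theta_v(\Pi))=L^{(v)}(\half,\Pi\otimes\chi)\qquad\text{for every character $\chi$ of }C_v .
\]
\end{theorem}

\begin{proof}
We rewrite the left side of \eqref{eq:birch} as a single integral over a covering space. Put $U=K\cap H(\A_f)$ and $S^H=H(F)\backslash H(\A)/UU_\infty$. By (K2), and because $Z(F)Z_\infty^\circ(Z(\A_f)\cap U)$ has finite index in $Z(\A)$, there is a constant $\gamma>0$ such that
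\begin{equation}\label{eq:gamma}
\int_{Z(\A)H(F)\backslash H(\A)}f(h)\,dh=\gamma\int_{S^H}f
\end{equation}
for every integrable $Z(\A)$-invariant function $f$ on $S^H$. This constant does not involve $v$.

Let $k=(k_1,k_2)\in UU_\infty$ act on the right of $H(\A)\times M_n(\F_v)$ by
\[
(h,X)k=(hk,\ \bar k_1^{-1}X\bar k_2),
\]
where the bar denotes the reduction of the component at $v$. Put
\[
\widetilde S_v=H(F)\backslash\big(H(\A)\times M_n(\F_v)\big)/UU_\infty .
\]
The groups $H(F)\cap hUU_\infty h^{-1}$ are central by (K2), and central elements act trivially on $M_n(\F_v)$. Hence $\widetilde S_v\to S^H$ is a covering whose fibre is $M_n(\F_v)$.

Consider the two functions
\begin{align*}
\widetilde\varphi(h,X)&=\varphi(h\,u(X))\in\C,\\
a(h,X)&=\eta^{-1}(\det h_2)\,q^{-n^2}\sum_{Y\in\GL_n(\F_v)}\psi_0(-\tr YX)\,\big[\nu(h)\det Y^{-1}\big]\in R[C_v].
\end{align*}
Both descend to $\widetilde S_v$. For $\widetilde\varphi$, this follows from $k\,u(k_{1,v}^{-1}Xk_{2,v})=u(X)\,k$ and the right $UU_\infty$-invariance of $\varphi$. For $a$, use (K1), note that $\nu(k)$ has the same image in $C_v$ as $\det\bar k_1/\det\bar k_2$, and substitute $Y'=\bar k_2Y\bar k_1^{-1}$.

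The function $a$ is invariant under $H_\infty^\circ$, so it has a constant value $a(\mathcal C)$ on each of the finitely many connected components $\mathcal C$ of $\widetilde S_v$. Using \eqref{eq:sun}, define
\[
\theta_v(\Pi)=\frac{\gamma}{z_\infty}\sum_{\mathcal C}a(\mathcal C)\int_{\mathcal C}\widetilde\varphi .
\]
We have $\chi(a(h,X))=\chi(\nu(h))\,\eta^{-1}(\det h_2)\,a_\chi(X)$. Summing over the fibres of the covering and applying \eqref{eq:gamma}, we find that $z_\infty\,\chi(\theta_v(\Pi))$ is the left side of \eqref{eq:birch}. This proves the interpolation formula.

By weak approximation, each component $\mathcal C$ contains a point $(\delta,X)$ with $\delta\in H(\A_f^p)$. Let $U_X\subseteq U$ be the stabilizer of $X$. Then $h\mapsto(h\delta,X)$ identifies $\mathcal C$ with $\Gamma\backslash D$, where $\Gamma=H(F)\cap H_\infty^\circ\,\delta U_X\delta^{-1}$. The open subgroup $U_X$ is contained in $u(X)Ku(X)^{-1}$. So $\Gamma$ has finite index in $\Gamma_g$, where $g=\delta u(X)\in G(\A_f^p)$, and $\int_{\mathcal C}\widetilde\varphi$ is the period \eqref{eq:period}. By Proposition \ref{prop:periods}, the theorem holds with $\cL=\gamma z_\infty^{-1}\cL_0$.
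\end{proof}

\section{\bf Galois considerations}\label{sec:galois}

Let $\Pi_1,\dots,\Pi_r\in\cA$ be pairwise non-isomorphic. Call a prime $p$ \emph{good} if it is odd, divides neither the discriminant nor the class number of $F$, and every $\Pi_i$ is unramified above $p$. Fix a good prime $p$. Fix also a finite set $\Sigma$ of places containing those above $p\infty$ and those at which some $\Pi_i$ ramifies.

We identify $\C$ with $\overline\Q_p$ by a field isomorphism, and write $|\cdot|$ and $|\cdot|_p$ for the two absolute values. Continuity and limits refer to $|\cdot|_p$. Let $\Fr_v\in\Gal_F$ be a geometric Frobenius element, and let $\varepsilon$ be the $p$-adic cyclotomic character, so that $\varepsilon(\Fr_v)=q_v^{-1}$. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements.

\subsection{Galois representations}
For $v\notin\Sigma$ write $L(s+\half,\Pi_{i,v})=P_{i,v}(q_v^{-s})^{-1}$. There is a continuous semisimple representation $\rho_i$ of $\Gal_F$ over $\overline\Q_p$ such that:
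\begin{enumerate}
\item[(G1)] for $v\notin\Sigma$, $\rho_i$ is unramified at $v$ and $\det(1-x\rho_i(\Fr_v))=P_{i,v}(x)$;
\item[(G2)] for $v\notin\Sigma$, every eigenvalue $\beta$ of $\rho_i(\Fr_v)$ satisfies $|\beta|=q_v^{-1/2}$;
\item[(G3)] $\rho_i$ is crystalline at all places above $p$.
\end{enumerate}
Indeed $\Pi_i\in\cA_n$ is regular algebraic and essentially self-dual, and $\rho_i$ is the twist by $\varepsilon^n$ of the representation in \cite[Thm.~2.1.1]{BLGGT}. The sign condition required there is automatic by \cite{Pa}. We do not need $\rho_i$ to be irreducible.

\subsection{A Kummer tower}
Let $F_M$ be the field generated over $F$ by all $p^M$-th roots of all elements of $\cO_F^\times$. It contains $\mu_{p^M}$, is Galois over $F$, and is unramified outside $p\infty$. Put
\[
F^\dagger=\bigcup_MF_M,\qquad \cN=\Gal(\overline F/F^\dagger).
\]

\begin{lemma}\label{lem:kummer}
Let $\tau$ be a continuous semisimple representation of $\Gal_F$ over $\overline\Q_p$ which is trivial on $\cN$ and crystalline above $p$. Then $\tau$ is a direct sum of integral powers of $\varepsilon$.
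\end{lemma}

\begin{proof}
We may assume that $\tau$ is irreducible. By Kummer theory, $A=\Gal(F^\dagger/F(\mu_{p^\infty}))$ is an abelian pro-$p$ group, and $gag^{-1}=a^{\varepsilon(g)}$ for $a\in A$ and $g\in\Gal_F$. Since $p$ is odd and unramified in $F$, an inertia group above $p$ contains an element $g_0$ such that $\varepsilon(g_0)$ topologically generates $\Z_p^\times$. Then $g_0$ and $A$ topologically generate $\Gal(F^\dagger/F)$.

The restriction $\tau|_A$ is a sum of finitely many characters $\lambda$, which are permuted by $\lambda\mapsto\lambda^b$ for $b\in\Z_p^\times$. They thus have finite order, and $\tau(A)$ is finite. Some positive power of $\tau(g_0)$ then centralizes $\tau(A)$, and so is scalar by Schur's lemma. Hence $\tau\otimes\tau^\vee$ has finite image.

A crystalline representation with finite image is unramified, so $\tau(g_0)$ is itself scalar. It follows that $\tau(a)^{\varepsilon(g_0)-1}=1$ for $a\in A$. As $\varepsilon(g_0)-1\in\Z_p^\times$, we get $\tau(A)=1$.

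Thus $\tau=\lambda_0\circ\varepsilon$ for a continuous character $\lambda_0$ of $\Z_p^\times$. Near $1$ we have $\lambda_0(x)=x^j$ for some $j\in\overline\Q_p$, and $j\in\Z$ because $\tau$ is Hodge--Tate. The character $\tau\varepsilon^{-j}$ is crystalline of finite order. It is therefore trivial on $g_0$, and hence trivial.
\end{proof}

\begin{lemma}\label{lem:indep}
If $b_1,\dots,b_r\in\Z$ and $\sum_ib_i\tr\rho_i(g)=0$ for all $g\in\cN$, then all $b_i$ vanish.
\end{lemma}

\begin{proof}
Let $\tau$ and $\tau'$ be irreducible constituents of $\bigoplus_i\rho_i$. The representation $\Hom(\tau,\tau')$ is crystalline, and it is semisimple by Chevalley's theorem. By Lemma \ref{lem:kummer}, its subrepresentation $\Hom_\cN(\tau,\tau')$ is a sum of characters $\varepsilon^j$. If $\varepsilon^j$ occurs, then $\tau'\cong\tau\otimes\varepsilon^j$, and (G2) forces $j=0$. Hence
\[
\Hom_\cN(\tau,\tau')=\Hom_{\Gal_F}(\tau,\tau').
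\]
Restrictions to the normal subgroup $\cN$ are semisimple. So non-isomorphic constituents stay irreducible and non-isomorphic on $\cN$, and their traces on $\cN$ are linearly independent.

The hypothesis now gives $\sum_ib_i[\rho_i]=0$ in the Grothendieck group of $\Gal_F$. By (G1), $\prod_iP_{i,v}^{b_i}=1$ for all $v\notin\Sigma$. Strong multiplicity one for isobaric representations \cite[Thm.~4.4]{JS} shows that all $b_i$ vanish.
\end{proof}

\begin{lemma}\label{lem:orderly}
There is $g\in\cN$ such that $\det(1-\rho_i(g))\neq0$ for all $i$.
\end{lemma}

\begin{proof}
Put $\rho=\bigoplus_i\rho_i$. Let $\mathbf G$ and $\mathbf N$ be the Zariski closures of the images of $\Gal_F$ and $\cN$ under $\rho\oplus\varepsilon$. Then $\mathbf G$ is reductive, possibly disconnected, and $\mathbf N$ is normal in it.

Every algebraic representation of $\mathbf G$ is a summand of a sum of tensor products of $\rho\oplus\varepsilon$ and its dual. It is therefore semisimple and crystalline as a representation of $\Gal_F$. By Lemma \ref{lem:kummer}, a faithful representation of $\mathbf G/\mathbf N$ is a sum of powers of the projection $\varepsilon:\mathbf G\to\GL_1$. Hence $\mathbf N$ contains the kernel of this projection.

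Take $v\notin\Sigma$. The group $\mathbf G$ contains the semisimple part of $(\rho\oplus\varepsilon)(\Fr_v)$, which in a suitable basis is $\diag(\beta_1,\dots,\beta_d,q_v^{-1})$. The Zariski closure of the group generated by this matrix consists of the diagonal matrices whose entries satisfy every multiplicative relation satisfied by $\beta_1,\dots,\beta_d,q_v^{-1}$. By (G2), a relation $\prod_j\beta_j^{a_j}=q_v^{b}$ forces $\sum_ja_j$ to be even. So $\diag(-1,\dots,-1,1)$ lies in $\mathbf G$, and hence in $\mathbf N$.

The regular function $\det(1-\rho)$ is thus not identically zero on $\mathbf N$. It cannot vanish on the image of $\cN$, which is Zariski dense there.
\end{proof}

\section{\bf Central values for $\GL_{2n}$}

We keep the notation of \S\ref{sec:galois}. Let $\gX$ be the group of characters of $p$-power order which are unramified at the places in $\Sigma$. For $m\geqslant0$, let $\gX_m\subseteq\gX$ consist of those of order at least $p^m$.

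We treat two cases at once. For $\chi\in\gX$, $x\in\C^\times$ and $g\in\Gal_F$, put
\begin{align*}
\text{(I)}\quad&\ell_i(\chi)=L(\half,\Pi_i\otimes\chi),& E_i(x,g)&=\det(1-x\rho_i(g));\\
\text{(II)}\quad&\ell_i(\chi)=|L(\half,\Pi_i\otimes\chi)|^2,& E_i(x,g)&=\det(1-x\rho_i(g))\det\big(1-x^{-1}\varepsilon(g)\rho_i(g)^{-1}\big).
\end{align*}
If $x$ is a root of unity and $v\notin\Sigma$, then by (G1) and (G2)
\begin{equation}\label{eq:euler}
E_i(x,\Fr_v)=P_{i,v}(x)\ \text{ in case (I)},\qquad E_i(x,\Fr_v)=|P_{i,v}(x)|^2\ \text{ in case (II)}.
\end{equation}
Let $\ell(\chi)$ and $E(x,g)$ be the vectors in $\C^r$ with these coordinates. Vectors are multiplied coordinatewise. Let $\cZ_m$ be the Zariski closure of $\ell(\gX_m)$, so that $\cZ_0\supseteq\cZ_1\supseteq\cdots$.

\subsection{Euler factors as $p$-adic limits}

\begin{prop}\label{prop:limit}
Let $\chi\in\gX$, let $x$ be a value of $\chi$, and let $g\in\cN$. Then $E(x,g)\,\ell(\chi)\in\cZ_m$ for every $m\geqslant1$.
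\end{prop}

\begin{proof}
Let $\Phi$ be a polynomial vanishing on $\cZ_m$. We must show that $\Phi(E(x,g)\ell(\chi))=0$.

Since $p$ is odd and prime to the class number, the image of $\chi$ is generated by the images of the inertia groups at places outside $\Sigma$. These groups lie in $\cN$ and in the kernel of every $\rho_i$. Multiplying $g$ by elements of them does not change $E(x,g)$, so we may assume that $\chi(g)=x$.

By Chebotarev's theorem there are distinct places $v_M\notin\Sigma$, for $M\geqslant m$, which do not divide $\mathfrak f_\chi$, and choices of Frobenius elements, such that
\begin{equation}\label{eq:cheb}
\Fr_{v_M}|_{F_M}=1,\qquad\chi(\Fr_{v_M})=x,\qquad\lim_{M\to\infty}\rho_i(\Fr_{v_M})=\rho_i(g)\ \text{ for all }i.
\end{equation}
The first condition also gives $\varepsilon(\Fr_{v_M})\to1=\varepsilon(g)$. We choose the $v_M$ outside the finite sets excluded by Theorem \ref{thm:theta} for the representations $\Pi_i\otimes\chi$.

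Let $v=v_M$. As $v$ splits completely in $F_M$, we have $p^M\mid q_v-1$, and every element of $\cO_F^\times$ is a $p^M$-th power in $\F_v$. By \eqref{eq:ray},
\[
\overline C_M:=C_v/C_v^{p^M}\cong\F_v^\times/(\F_v^\times)^{p^M}
\]
is cyclic of order $p^M$, and each of its non-trivial characters is ramified at $v$.

Let $\theta\mapsto\theta^*$ be the conjugate-linear involution of $\C[C_v]$ which inverts group elements. Put $\theta_i=\theta_v(\Pi_i\otimes\chi)$. Let $\vartheta_i\in\C[\overline C_M]$ be the image of $\theta_i$ in case (I), and of $\theta_i\theta_i^*$ in case (II). A ramified twist of an unramified local representation has Euler factor $1$. So Theorem \ref{thm:theta} and \eqref{eq:euler} give, for every character $\chi'$ of $\overline C_M$,
\begin{equation}\label{eq:values}
\chi'(\vartheta_i)=\begin{cases}\ell_i(\chi\chi')&\text{if }\chi'\neq1,\\ E_i(x,\Fr_v)\,\ell_i(\chi)&\text{if }\chi'=1.\end{cases}
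\end{equation}

A finitely generated $R$-submodule of $\C$ is bounded for $|\cdot|_p$, and its complex conjugate is again such a module. By Theorem \ref{thm:theta} and the ultrametric inequality, there is a constant $b$, independent of $M$, such that every coefficient of
\[
\Theta_M=\Phi(\vartheta_1,\dots,\vartheta_r)\in\C[\overline C_M]
\]
has $p$-adic absolute value at most $b$.

If $\chi'$ has order at least $p^m$, then $\chi\chi'\in\gX_m$, as one sees by restricting to inertia at $v$. For such $\chi'$ we get $\chi'(\Theta_M)=\Phi(\ell(\chi\chi'))=0$. These $\chi'$ are exactly the characters which are non-trivial on the subgroup of $p^{m-1}$-th powers in $\overline C_M$. So $\Theta_M$ is invariant under translation by this subgroup, which has order $p^{M-m+1}$.

The sum of the coefficients of $\Theta_M$ is therefore $p^{M-m+1}$ times the sum of some of them. By \eqref{eq:values} for $\chi'=1$, this gives
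\[
\big|\Phi\big(E(x,\Fr_{v_M})\,\ell(\chi)\big)\big|_p\leqslant b\,p^{m-1-M}.
\]
Letting $M\to\infty$ and using \eqref{eq:cheb} completes the proof.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\Pi_1,\dots,\Pi_r\in\cA$ be pairwise non-isomorphic, let $p$ be a good prime, and let $\Sigma$ be as in \S\ref{sec:galois}. In both cases {\rm(I)} and {\rm(II)}, and for every $m\geqslant0$,
\[
\cZ_m=\bigcup_{\chi\in\gX}\C^{I(\chi)} .
\]
In particular, if $L(\half,\Pi_i)\neq0$ for all $i$, then $\ell(\gX_m)$ is Zariski dense in $\C^r$.
\end{theorem}

\begin{proof}
The decreasing sequence of closed sets $\cZ_m$ is eventually constant. Call its final value $\cZ$. Let $x\in\mu_{p^\infty}$ and $g\in\cN$. For large $m$, every $\chi\in\gX_m$ takes the value $x$, and $\ell(\gX_m)$ is dense in $\cZ$. Proposition \ref{prop:limit} therefore gives
\begin{equation}\label{eq:stable}
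E(x,g)\,\cZ\subseteq\cZ .
\end{equation}

The set $T=\{y\in(\C^\times)^r\mid y\cZ\subseteq\cZ\}$ is a Zariski closed submonoid of $(\C^\times)^r$, and hence a subgroup. Suppose that an algebraic character $y\mapsto\prod_iy_i^{b_i}$ is trivial on $T$, and fix $g\in\cN$. For all but finitely many $x\in\mu_{p^\infty}$, the coordinates of $E(x,g)$ are non-zero, so $E(x,g)\in T$ by \eqref{eq:stable}. Hence
\[
\prod_iE_i(x,g)^{b_i}=1
\]
as rational functions of $x$.

For $\beta\in\C^\times$, let $m_i(\beta)$ be the multiplicity of $\beta$ as an eigenvalue of $\rho_i(g)$. The order of $E_i(x,g)$ at $x=\beta^{-1}$ is $m_i(\beta)$ in case (I). It is $2m_i(\beta)$ in case (II), because $\varepsilon(g)=1$. Thus $\sum_ib_im_i(\beta)=0$ for all $\beta$, and so $\sum_ib_i\tr\rho_i(g)=0$. As $g\in\cN$ was arbitrary, Lemma \ref{lem:indep} shows that all $b_i$ vanish. Hence $T=(\C^\times)^r$.

Now take $g$ as in Lemma \ref{lem:orderly}, so that $E(1,g)\in(\C^\times)^r$ in both cases. For $\chi\in\gX$, Proposition \ref{prop:limit} gives $E(1,g)\ell(\chi)\in\cZ$. So $\cZ$ contains the closure of the $T$-orbit of this point, which is $\C^{I(\chi)}$. We obtain
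\[
\bigcup_{\chi\in\gX}\C^{I(\chi)}\subseteq\cZ\subseteq\cZ_m\subseteq\cZ_0 .
\]
The left side is a finite union of subspaces and contains $\ell(\gX)$. Hence it contains $\cZ_0$, and all these sets are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The closed set $\bigcup_\xi\C^{I(\xi)}$ contains all the points in question. Conversely, fix $\xi$ and apply Theorem \ref{thm:main} to the representations $\Pi_i\otimes\xi$, with a prime $p$ that is good for them. It shows that $\C^{I(\xi)}$ lies in the closure of the points attached to the characters $\xi\chi$ with $\chi\in\gX_m$. For large $m$, all these characters have order greater than $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $B$ so that the assumed relation holds for all characters of order greater than $B$. By \eqref{eq:NV} and Theorem \ref{thm:B} with $r=1$, there are characters $\xi$ of arbitrarily large order with $L(\half,\Pi\otimes\xi)\neq0$. Choose one of order greater than $B$ such that $\omega_\Pi\xi^{2n}$ has order greater than $2$.

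Put $\pi=\Pi\otimes\xi$ and $\pi'=\Pi'\otimes\xi$. Comparing central characters shows that $\pi\not\cong\pi^\vee$, and the relation at $\xi$ shows that $L(\half,\pi')\neq0$. By unitarity,
\begin{equation}\label{eq:conj}
L(\half,\pi^\vee\otimes\chi)=\overline{L(\half,\pi\otimes\chi^{-1})},
\end{equation}
and likewise for $\pi'$. So $\pi,\pi',\pi^\vee,\pi'^\vee$ are members of $\cA$ with non-zero central values. Choose $p$ and $\Sigma$ for these four representations, with $\Sigma$ containing the primes dividing $\mathfrak f_\xi$.

For large $m$ and $\chi\in\gX_m$, the characters $\xi\chi$ and $\xi\chi^{-1}$ have order greater than $B$, and they have the same conductor $\mathfrak f_\xi\mathfrak f_\chi$. Eliminating $c(\mathfrak f_\xi\mathfrak f_\chi)$ from the two corresponding relations and using \eqref{eq:conj}, we get
\[
|L(\half,\pi\otimes\chi)|^2\,|L(\half,\pi'^\vee\otimes\chi)|^2=|L(\half,\pi'\otimes\chi)|^2\,|L(\half,\pi^\vee\otimes\chi)|^2 .
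\]
Apply case (II) of Theorem \ref{thm:main} to the distinct representations among the four. It shows that the two sides are the same monomial, that is, $\{\pi,\pi'^\vee\}=\{\pi',\pi^\vee\}$ as multisets. Since $\pi\not\cong\pi^\vee$, we conclude that $\pi\cong\pi'$, and hence $\Pi\cong\Pi'$.
\end{proof}

\subsection{Variations}

\begin{corollary}[Unconditional determination]\label{cor:uncond}
Theorem \ref{thm:A} holds without assumption \eqref{eq:NV}, for every $\Pi'\in\cA$, in each of the following cases:
\begin{enumerate}
\item[(i)] $n=1$;
\item[(ii)] $n=2$ and $F=\Q$;
\item[(iii)] the weight of $\Pi$ satisfies $\mu_{\sigma,n}>\mu_{\sigma,n+1}$ for all $\sigma$, and there is a prime $p$ such that, at all places above $p$, $\Pi$ is unramified and ordinary for the parabolic subgroup of type $(n,n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition \eqref{eq:NV} holds by \cite{Ro2} in case (i) and by \cite[Thm.~1]{RY} in case (ii). In case (iii), \cite[Thm.~A]{DJR} gives $L(\half,\Pi\otimes(\chi\circ\mathrm N_{F/\Q}))\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
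\end{proof}

\begin{corollary}[Unconditional independence]\label{cor:examples}
Consider the following functions of a Dirichlet character $\chi$:
\[
L(E,\chi,1),\qquad L(\half,\Sym^{2k-1}\pi(\Delta)\otimes\chi).
\]
Here $E$ runs over the isogeny classes of elliptic curves over $\Q$, $k$ runs over the positive integers, and $\pi(\Delta)$ is the unitary representation attached to $\Delta$. Taken together, these functions are algebraically independent over $\C$.
\end{corollary}

\begin{proof}
By modularity, the isogeny classes give distinct members of $\cA_1$. By \cite{NT}, $\Sym^{2k-1}\pi(\Delta)$ is cuspidal, everywhere unramified and cohomological, with $\mu_k=5=-\mu_{k+1}$. Its exterior square $L$-function is $\prod_{j=0}^{k-1}L(s,\Sym^{4j}\pi(\Delta))$, which has a pole at $s=1$. So it has a Shalika model (see \cite[\S2.3]{JST}). It is ordinary at $11$, since the eleventh coefficient of $\Delta$ is $534612\equiv1\pmod{11}$.

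By \cite{Ro1} and \cite[Thm.~A]{DJR}, each of our functions is non-zero at all but finitely many characters of $11$-power conductor. No finite product of them vanishes identically, so Theorem \ref{thm:B} applies.
\end{proof}

Anamby and Pal \cite{AP} determine a pair of newforms over $\Q$ from a product of two central values, twisted by two independently varying characters. For representations in $\cA$ a single character suffices, with any number of factors.

\begin{corollary}[Products]
Let $\Pi_1,\dots,\Pi_r,\Pi'_1,\dots,\Pi'_s\in\cA$, not necessarily distinct, and let $c$ be a real constant. Suppose that
\[
\prod_{i=1}^r|L(\half,\Pi_i\otimes\chi)|=c\prod_{j=1}^s|L(\half,\Pi'_j\otimes\chi)|
\]
for all but finitely many characters $\chi$, and that the left side is non-zero for some character. Then $c=1$, $r=s$, and the $\Pi'_j$ are a permutation of the $\Pi_i$.
\end{corollary}

\begin{proof}
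By Theorem \ref{thm:B}, the left side is non-zero at characters of arbitrarily large order. So both sides are non-zero at some character. Square the relation and apply Theorem \ref{thm:B} to the distinct representations that occur.
\end{proof}

Finally, let $\Q(\Pi)$ be the field of rationality of $\Pi_f$. For newforms over $\Q$, the generation of Hecke fields by twisted central values is studied in \cite{LR}, and by their absolute squares in \cite{BBMM}. Those papers work with twists of $p$-power conductor and over smaller base fields. Over $\Q^{\rm ab}$ we can treat every rank and every power.

\begin{corollary}[Hecke fields]\label{cor:hecke}
Let $\Pi\in\cA$ with $L(\half,\Pi)\neq0$, and let $k\geqslant1$. For infinitely many characters $\chi$, the number $\big(L(\half,\Pi\otimes\chi)/L(\half,\Pi)\big)^k$ generates $\Q^{\rm ab}\cdot\Q(\Pi)$ over $\Q^{\rm ab}$.
\end{corollary}

\begin{proof}
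For $\sigma\in\mathrm{Aut}(\C/\Q^{\rm ab})$, the conjugate ${}^\sigma\Pi$ lies in $\cA$ \cite[Thm.~5.3]{GaR}. It is isomorphic to $\Pi$ if and only if $\sigma$ fixes the number field $\Q(\Pi)$. Let $\Pi_1,\dots,\Pi_r$ be the distinct conjugates.

Such a $\sigma$ fixes character values and Gauss sums. So the reciprocity law \cite[Thm.~7.1.2]{GR} gives a constant $c_\sigma\neq0$ with
\[
\sigma\big(L(\half,\Pi\otimes\chi)\big)=c_\sigma\, L(\half,{}^\sigma\Pi\otimes\chi)
\]
for all $\chi$ trivial at infinity. Hence $L(\half,\Pi_i)\neq0$ for all $i$, and the conjugates of our number over $\Q^{\rm ab}$ are the numbers $\big(L(\half,\Pi_i\otimes\chi)/L(\half,\Pi_i)\big)^k$.

By Theorem \ref{thm:main}, each $\gX_m$ contains a character for which these $r$ numbers are pairwise distinct. It is trivial at infinity because its order is odd. For this character, $\sigma$ fixes our number if and only if it fixes $\Q(\Pi)$.
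\end{proof}

\end{document}
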